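\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\def\F{\mathbb F}\def\R{\mathbb R}\def\C{\mathbb C}\def\HH{\mathbb H}
\def\cH{\mathcal H}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cT{\mathcal T}\def\cN{\mathcal N}\def\cM{\mathcal M}
\def\cP{\mathcal P}\def\cB{\mathcal B}\def\cW{\mathcal W}\def\cY{\mathcal Y}
\def\ct{\operatorname{ct}}\def\tr{\operatorname{tr}}\def\re{\operatorname{Re}}
\def\la{\langle}\def\ra{\rangle}

\begin{document}

\title[Canonical functions and sharp inequalities]
{Canonical functions and sharp Hardy--Littlewood--Sobolev inequalities in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
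We find the best constant and all extremals in the conformally invariant Hardy--Littlewood--Sobolev inequality for the Berezin kernel on the Stiefel manifold of $r$-frames in $\R^N$, $\C^N$ or $\HH^N$. We assume $N\ge 2r$ in the complex case, and slightly more in the other two. All exponents in the Wallach set below the unitary axis are covered. For $r=1$ these are the theorems of Lieb, Frank--Lieb and Christ--Liu--Zhang. As a consequence we obtain sharp Sobolev inequalities on the symmetric spaces of $O(q,r)$, $U(q,r)$ and $Sp(q,r)$. Their extremals are exactly the multiples of translates of the canonical function, and the Bernstein--Sato formula for this function is the Euler--Lagrange equation.
\end{abstract}

\maketitle

\section*{Introduction}

Many of the basic inequalities of Euclidean Fourier analysis are saturated by Gaussians. On a noncompact symmetric space with root system of type BC and rank $r$, Zhang \cite{Z2} proposed the canonical function
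$$f_\delta(t)=\prod_{j=1}^r\cosh^\delta t_j$$
as the substitute for the Gaussian. It is the kernel of the Berezin transform, and its spherical transform is a product of Gamma functions \cite{UU,DP,Ne1,Z1,Z2}. Zhang derived this product, for arbitrary multiplicities, from a formula of Bernstein--Sato type,
\begin{equation}\label{BS}
\prod_{j=1}^r\bigl((\delta+\rho_1)^2-D_j^2\bigr)f_\delta=\text{const}\cdot f_{\delta-2},
\end{equation}
in which the $D_j$ are the Cherednik operators. Since $f_{\delta-2}$ is a power of $f_\delta$, formula \eqref{BS} says that the canonical function is a critical point for a Sobolev inequality of order $2r$. We ask whether it is the extremal.

Take for instance the unit disk. There \eqref{BS}, with $\delta=-\sigma$, reads
$$\bigl(-\nabla^2+\sigma(\sigma-2)\bigr)\cosh^{-\sigma}t=\sigma^2\cosh^{-\sigma-2}t .$$
For an integer $\sigma\ge2$, regard the disk as the range of the first coordinate on the unit sphere of $\C^{\sigma+1}$. The corresponding Sobolev inequality is then a special case of the inequality of Jerison and Lee \cite{JL} on that sphere, and $\cosh^{-\sigma}t$ is indeed extremal. To argue in this way in rank $r$, one needs a sharp inequality on a Stiefel manifold in place of the sphere.

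That inequality is our main result, Theorem \ref{main}. Let $S$ be the set of complex $N\times r$ matrices with $x^*x=1$, where $N\ge2r$, and let $dx$ be its invariant probability measure. In this case the theorem gives
\begin{multline*}
\int_S\int_S\frac{f(x)f(y)}{|\det(1-x^*y)|^{2\alpha}}\,dx\,dy\\
\le\ \prod_{j=N-r+1}^{N}\frac{\Gamma(j)\Gamma(j-2\alpha)}{\Gamma(j-\alpha)^2}\ \|f\|_{N/(N-\alpha)}^2
\end{multline*}
for every $\alpha\in\{1,\dots,r-1\}\cup(r-1,\infty)$ for which the kernel is integrable. Equality holds only for multiples of $|\det(1-w^*x)|^{2\alpha-2N}$, $\|w\|<1$. After normalization the inequality continues to all such $\alpha<N/2$, and it has real and quaternionic versions. For $r=1$ the three versions are due to Lieb \cite{Li}, Frank and Lieb \cite{FL1}, and Christ, Liu and Zhang \cite{CLZ}. To our knowledge the result is new for every $r\ge2$. We deduce sharp Sobolev and logarithmic Sobolev inequalities on $S$. In Theorem \ref{sob} we answer the question above for $O(q,r)$, $U(q,r)$ and $Sp(q,r)$, for a discrete set of $\delta$ and for a continuous family of fractional versions of \eqref{BS}. Related extremal properties of the canonical function among holomorphic functions in rank one are proved in \cite{Ku,Ka}.

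We use the second variation method of Frank and Lieb \cite{FL1,FL2}, which builds on an idea of Hersch \cite{He}, together with the subcritical approximation of Hang and Wang \cite{HW}. This reduces the theorem to a linear inequality that compares the Berezin kernel with its product by $\re\tr x^*y$. In rank one that inequality can be checked on each spherical harmonic by an explicit formula. In higher rank there are two obstacles. The representation of the compact group on $L^2(S)$ has unbounded multiplicities, so the inequality is one between matrices of arbitrary size. Moreover, multiplication by a coordinate can add to a Young diagram a box of negative content, and these terms have the wrong sign. The new step is Theorem \ref{key}, which shows that they are always outweighed by the others. It is proved by counting the signature of a split Casimir operator and then tensoring with a fundamental representation.

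Section 1 fixes the notation. In Section 2 we diagonalize the Berezin kernel and prove that it is bounded at the critical exponent. Section 3 contains the linear inequality and Section 4 the main theorem. The application to symmetric spaces is in Section 5.

\section{Harmonic analysis on Stiefel manifolds}

Let $\F=\R,\C$ or $\HH$ and $d=\dim_\R\F$. When convenient we write quaternionic matrices as complex matrices of twice the size. Fix integers $N>r\ge1$ and put
$$
\begin{array}{c|cccc}
\F& e&\kappa=d/e&\ell=er& m\\ \hline
\R&1&1&r&N-1\\
\C&1&2&r&N\\
\HH&2&2&2r&2N+1
\end{array}
$$
so that $\kappa m=d(N+1)-2$. Let
$$\Lambda=\ell\quad(\F=\C),\qquad \Lambda=\ell+\frac{2\ell}{m-2\ell+1}\quad(\F=\R,\HH).$$
We assume throughout that
\begin{equation}\label{H}
m\ge2\ell\quad\text{and}\quad\Lambda\le m/2 .
\end{equation}
For $\F=\C$ this means $N\ge2r$. For $\F=\R,\HH$ it holds whenever $N\ge2r+2\sqrt r+1$.

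If $u\in\F^{r\times r}$ has singular values $s_1,\dots,s_r$, we put $\Delta(u)=(s_1\cdots s_r)^\kappa$. In the three cases this is $|\det u|$, $|\det u|^2$ and the complex determinant of $u$. Let
$$S=\{x\in\F^{N\times r}:x^*x=1\},\qquad \cD=\{w\in\F^{N\times r}:\|w\|<1\}.$$
Then $S=K/K'$ with $K=U(N,\F)$ and $K'=U(N-r,\F)$. We give $S$ its invariant probability measure. The letter $\chi$ runs over the $dNr$ real coordinates of $x$, so $\sum_\chi\chi^2=r$ on $S$.

The group $K$ acts on $E=\C^{eN}=E_0\oplus E'$. Here $E_0=\C^\ell$ is the space fixed by $K'$, with basis $e_1,\dots,e_\ell$. Let $\{Y_i\}$ be an orthonormal basis of the Lie algebra of $K$ for the form $\frac\kappa2\re\tr_\F Y^*Z$, and let $\cC=-\sum Y_i^2$. Then $\cC=m$ on $E$. The Casimir operator of $K'$ equals $m-\ell$ on $E'$.

Let $\cY$ be the set of Young diagrams with at most $\ell$ rows if $\F=\R,\HH$, and the set of pairs $\tau=(\tau^+,\tau^-)$ of such diagrams if $\F=\C$. Let $V_\tau$ be the irreducible representation of $K$ labelled by $\tau$ in the usual way. Let $F_\tau$ be the irreducible $GL_\ell(\C)$-module with diagram $\tau$, or $F_{\tau^+}\otimes F_{\tau^-}$ for a pair. A box $s$ in row $i$ and column $j$ has content $\ct(s)=j-i\ge1-\ell$. The following facts are classical in the stable range $m\ge2\ell$; see \cite{Ge,Ho,GW}.

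\begin{enumerate}
\item[(a)] The irreducible representations with nonzero $K'$-fixed vectors are the $V_\tau$, $\tau\in\cY$, and $\dim V_\tau^{K'}=\dim F_\tau$. Thus $L^2(S)=\bigoplus\cH_\tau$, where $\cH_\tau$ is spanned by the functions $k\mapsto\la kv,v'\ra$ with $v\in V_\tau^{K'}$, $v'\in V_\tau$. The polynomials of degree at most $n$ restrict to $\bigoplus_{|\tau|\le n}\cH_\tau$.
\item[(b)] The product $V_\tau\otimes E$ is multiplicity free. Its constituents with $K'$-fixed vectors are the $V_{\tau'}$, $\tau'\in\cY$, obtained by adding or removing one box. For $\F=\C$ the box is added to $\tau^+$ or removed from $\tau^-$.
\item[(c)] On $V_\tau$ and on $\cH_\tau$ the operator $\cC$ is the scalar $\cC(\tau)=m|\tau|+2\sum_{s\in\tau}\ct(s)$.
\end{enumerate}

Let $P_\tau$ be the projection onto $\cH_\tau$. By (b), $P_{\tau'}\chi\cH_\tau=0$ unless $\tau'$ and $\tau$ differ by one box $s$. In that case we put
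\begin{equation}\label{theta}
\theta(\tau',\tau)=\frac{\cC(\tau')-\cC(\tau)-m}{2}=
\begin{cases}\ct(s),& s\text{ added},\\ -m-\ct(s),& s\text{ removed}.\end{cases}
\end{equation}
So $\theta\ge1-\ell$ in the first case and $\theta\le-(m-\ell+1)$ in the second.

The group $G=U(N,r;\F)$ acts on $S$ and $\cD$ by $gx=(g_{11}x+g_{12})(g_{21}x+g_{22})^{-1}$. The function $j(g,x)=\Delta(g_{21}x+g_{22})$ is a cocycle, and
\begin{gather}
\Delta(1-(gx)^*gy)=j(g,x)^{-1}j(g,y)^{-1}\Delta(1-x^*y),\label{cov}\\
j(g,x)=\Delta(1-w^*w)^{-1/2}\Delta(1-w^*x),\qquad w=g^{-1}0.\label{jw}
\end{gather}
For $b\in\F^{N\times r}$ let $g_t=\exp t\left(\begin{smallmatrix}0&b\\ b^*&0\end{smallmatrix}\right)$. This flow is generated by the vector field $X_b(x)=b-xb^*x$, and
$$\frac{d}{dt}\Big|_{t=0}j(g_t,x)=\chi_b(x):=\kappa\re\tr_\F b^*x .$$
The number $Y\chi_b(x)$ is the inner product of $Y$ with $bx^*-xb^*$, so $X_b=\sum_i(Y_i\chi_b)Y_i$. It follows that $\operatorname{div}X_b=-m\chi_b$ and $[\cC,\chi_b]=m\chi_b-2X_b$. Therefore
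\begin{equation}\label{Xb}
d(gx)=j(g,x)^{-m}dx,\qquad
P_{\tau'}X_bf=-\theta(\tau',\tau)P_{\tau'}\chi_bf\quad(f\in\cH_\tau).
\end{equation}
Finally, put $\pi_s(g^{-1})f=j(g,\cdot)^{-s}f\circ g$. For real $s\in(0,m]$ this representation is isometric on $L^{m/s}(S)$, and $\pi_s$ is dual to $\pi_{m-s}$.

\section{The Berezin kernel as an intertwining operator}

We write $\beta=m-\alpha$ from now on. For $\re\alpha\le m/2$ define
\begin{equation}\label{Adef}
A_\alpha=\sum_{\tau\in\cY}a_\tau P_\tau,\qquad
a_\tau=\prod_{s\in\tau}\frac{\alpha+\ct(s)}{\beta+\ct(s)} .
\end{equation}
Since $\ct(s)>-m/2$, each factor has modulus at most $1$. Thus $A_\alpha$ is a family of contractions of $L^2(S)$, holomorphic in $\alpha$. For real $\alpha\in(0,m/2)$ it is symmetric and preserves real functions. It is then positive semidefinite if $\alpha$ belongs to the Wallach set
$$\cW=\{1,\dots,\ell-1\}\cup(\ell-1,\infty).$$

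We recall Neretin's evaluation \cite{Ne2} of the Hua-type integral $Z(\alpha)=\int_S\Delta(1-x^*y)^{-\alpha}dy$. It converges for $\re\alpha<(m-\ell+e)/2$, and
\begin{equation}\label{Z}
Z(\alpha)=\prod_{j=N-r+1}^{N}
\frac{\Gamma(\frac{dj}2)\,\Gamma(\frac d2(j+1)-1-\kappa\alpha)}
{\Gamma(\frac{dj}2-\frac{\kappa\alpha}2)\,\Gamma(\frac d2(j+1)-1-\frac{\kappa\alpha}2)} .
\end{equation}

The proof of the next lemma is the spectrum generating argument of \cite{BOO}. The structure of these principal series is studied in \cite{LL}.

\begin{lemm}\label{inter}
For $\re\alpha<(m-\ell+e)/2$,
$$\int_S\Delta(1-x^*y)^{-\alpha}f(y)\,dy=Z(\alpha)A_\alpha f(x).$$
For $\re\alpha<m/2$ and $g\in G$ we have $A_\alpha\pi_\beta(g)=\pi_\alpha(g)A_\alpha$.
\end{lemm}

\begin{proof}
Let $\re\alpha\le0$, and let $I$ be the integral operator. By \eqref{cov} and \eqref{Xb} it intertwines $\pi_\beta$ and $\pi_\alpha$. In particular it preserves each $\cH_\tau$. Differentiating along $g_t$ and using \eqref{Xb} gives
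$$(\theta+\beta)\,IP_{\tau'}\chi_bf=(\theta+\alpha)\,P_{\tau'}\chi_bIf,\qquad f\in\cH_\tau .$$
By (a), $\cH_{\tau'}$ is spanned by the spaces $P_{\tau'}\chi_b\cH_\tau$ with $|\tau|=|\tau'|-1$. Induction on $|\tau|$ shows that $I=Z(\alpha)A_\alpha$. Both claims follow by analytic continuation.
\end{proof}

\begin{lemm}\label{bdd}
Let $0<\alpha<m/2$ and $p_*=m/\beta$. Then $A_\alpha$ is bounded from $L^{p_*}(S)$ to $L^{p_*'}(S)$. It is compact from $L^p(S)$ to $L^{p'}(S)$ when $p_*<p\le2$.
\end{lemm}

\begin{proof}
On the line $\re\alpha=0$ the kernel has modulus one, so $\|A_\alpha\|_{L^1\to L^\infty}=|Z(\alpha)|^{-1}$. By \eqref{Z} and Stirling's formula this is finite and grows at most polynomially. On the line $\re\alpha=m/2$ the operator is a contraction of $L^2$. Stein's interpolation theorem \cite{St} gives the first claim.

The factors in \eqref{Adef} coming from a longest row show that $a_\tau\to0$ as $|\tau|\to\infty$. Hence $A_\alpha-A_\alpha e^{-t\cC}\to0$ in the $L^2$ operator norm as $t\to0$. This difference is uniformly bounded from $L^{p_*}$ to $L^{p_*'}$. By the Riesz--Thorin theorem it tends to zero as an operator from $L^p$ to $L^{p'}$. Finally, $A_\alpha e^{-t\cC}$ has a smooth kernel and is compact.
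\end{proof}

\section{A resolvent inequality}

For $f\in\cH_\tau$ put
$$w_{\tau'}(f)=\sum_\chi\|P_{\tau'}\chi f\|^2,\qquad\text{so that}\qquad \sum_{\tau'}w_{\tau'}(f)=r\|f\|^2 .$$
The following theorem is the main step of the paper.

\begin{theo}\label{key}
Let $\Lambda\le c\le m-\ell$. For all $\tau\in\cY$ and $f\in\cH_\tau$,
$$\sum_{\tau'}w_{\tau'}(f)\,\frac{\theta(\tau',\tau)}{\theta(\tau',\tau)+c}\ \ge\ 0 .$$
\end{theo}

The negative terms are those in which a box of negative content is added. We shall control them with three lemmas.

Put $\mu=m-\ell$, so that $\mu\ge\ell$. For a finite-dimensional unitary representation $W$ of $K$, consider the Hermitian operator $L=-\sum_iY_i\otimes Y_i$ on
$$(W\otimes E)^{K'}=\cT\oplus\cN,\qquad \cT=W^{K'}\otimes E_0,\quad \cN=(W\otimes E')^{K'} .$$
If $W=V_\tau$, this space is $\bigoplus_{\tau'}V_{\tau'}^{K'}$, and $L=\theta(\tau',\tau)$ on $V_{\tau'}^{K'}$.

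Choose the $Y_i$ so that some of them span the Lie algebra of $K'$. Only these have a nonzero compression to $E'$. For them, $Y_i\otimes1=-1\otimes Y_i$ on $\cN$. So the compression of $L$ to $\cN$ is minus the Casimir operator of $K'$ on $E'$, and
\begin{equation}\label{block}
L=\begin{pmatrix}R&B^*\\ B&-\mu\end{pmatrix}\quad\text{on }\cT\oplus\cN .
\end{equation}
We write $R_W,B_W$ when $W$ has to be specified. Compressed resolvents of $L$ also appear in Olshanski's centralizer construction (see \cite{Mo}), but we need only linear algebra.

\begin{lemm}\label{sign}
For every $W$,
$$\cM_W:=\ell-1+R+\frac{B^*B}{\mu-\ell+1}\ \ge\ 0\quad\text{on }\cT .$$
\end{lemm}

\begin{proof}
We may assume that $W$ is irreducible and $\cT\ne0$, so $W=V_\tau$. Let $\ell-1<t<\mu$. By \eqref{theta}, $t+L$ is positive on the summands in which a box is added and negative on the others. By (a), (b) and Pieri's rule for $GL_\ell$, the number of its positive eigenvalues is
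$$\sum_{\tau'\supset\tau}\dim F_{\tau'}=\ell\dim F_\tau=\dim\cT .$$
On the other hand, by \eqref{block}, $t+L$ is congruent to
$$\Bigl(t+R+\frac{B^*B}{\mu-t}\Bigr)\oplus(t-\mu).$$
The second block is negative, so the first is positive definite. Now let $t\to\ell-1$.
\end{proof}

Let $U=V_{(1^{\ell-1})}$. For $\F=\C$ the column is taken in $\tau^+$, so that $U=\bigwedge^{r-1}E$. By (a), $\dim U^{K'}=\ell$.

\begin{lemm}\label{fund}
There is an orthonormal basis $u_1,\dots,u_\ell$ of $U^{K'}$ such that the vector $\omega=\sum_au_a\otimes e_a$ satisfies $\cM_U\omega=0$. Moreover $\cM_U\le\Lambda$.
\end{lemm}

\begin{proof}
The constituent $V_{(1^\ell)}$ of $U\otimes E$ contains exactly one $K'$-fixed line, and $L=1-\ell$ on it. Let $\omega+\eta\in\cT\oplus\cN$ span this line. By \eqref{block},
$$B\omega=(\mu-\ell+1)\eta,\qquad(\ell-1+R)\omega+B^*\eta=0 .$$
Hence $\omega\ne0$ and $\cM_U\omega=0$. The subgroup $U(r,\F)$ of $K$ commutes with $K'$, so it multiplies $\omega$ by a unitary character. It acts irreducibly on $E_0$. Write $\omega=\sum u_a\otimes e_a$. By Schur's lemma the Gram matrix of the $u_a$ is scalar, and we can normalize it to be the identity.

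The only possible eigenvalues of $L$ on $(U\otimes E)^{K'}$ are $1$, $1-\ell$ and $-\mu-2$. If $\F=\C$, the center of $K'$ shows that $\cN=0$, and so $\cM_U\le\ell$. In general we take Schur complements in $1-L\ge0$ and $\mu+2+L\ge0$. This gives
$$1-R\ge\frac{B^*B}{\mu+1},\qquad \mu+2+R\ge\frac{B^*B}{2}.$$
Adding the two inequalities yields $B^*B\le2(\mu+1)$. The first one then gives
$$\cM_U\le\ell+\Bigl(\frac1{\mu-\ell+1}-\frac1{\mu+1}\Bigr)B^*B\le\ell+\frac{2\ell}{\mu-\ell+1}.\qedhere$$
\end{proof}

\begin{lemm}\label{res}
Let $V=V_\tau$, $v\in V^{K'}$ and $\Lambda\le c\le\mu$. Then
$$J:=\sum_{a=1}^\ell\bigl\la(c+L)^{-1}(v\otimes e_a),v\otimes e_a\bigr\ra\le\frac\ell c\,\|v\|^2 .$$
\end{lemm}

\begin{proof}
The operator $c+L$ is invertible by \eqref{theta}. Write $(c+L)^{-1}(v\otimes e_a)=g_a+\eta_a\in\cT\oplus\cN$. By \eqref{block},
$$(c+R_V)g_a+B_V^*\eta_a=v\otimes e_a,\qquad B_Vg_a=(\mu-c)\eta_a .$$
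Put $g=\sum_ag_a\otimes u_a$, regarded as an element of $V^{K'}\otimes U^{K'}\otimes E_0$. Since $0\le\mu-c\le\mu-\ell+1$,
\begin{equation}\label{J1}
\begin{split}
J&=c\|g\|^2+\la R_Vg,g\ra+(\mu-c)\sum_a\|\eta_a\|^2\\
&\ge c\|g\|^2+\la R_Vg,g\ra+\frac{\|B_Vg\|^2}{\mu-\ell+1}.
\end{split}
\end{equation}

We now apply Lemma \ref{sign} to $W=V\otimes U$ and the vector $g$. We have $R_Wg=R_Vg+R_Ug$ and $B_Wg=B_Vg+B_Ug$, where
$$B_Vg\in(V\otimes E')^{K'}\otimes U^{K'},\qquad B_Ug\in V^{K'}\otimes(U\otimes E')^{K'} .$$
These two vectors are orthogonal. Indeed, $(V\otimes E')^{K'}$ is orthogonal to $V^{K'}\otimes E'$, because $E'$ has no $K'$-fixed vector. Thus
$$\la R_Vg,g\ra+\frac{\|B_Vg\|^2}{\mu-\ell+1}+\la\cM_Ug,g\ra\ge0 .$$

Write $g=\gamma\otimes\omega+g_0$ with $g_0\perp V^{K'}\otimes\omega$. Lemma \ref{fund} gives $\la\cM_Ug,g\ra\le\Lambda\|g_0\|^2$. Hence \eqref{J1} implies
$$J\ge c\|g\|^2-\Lambda\|g_0\|^2\ge c\ell\|\gamma\|^2 .$$
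But $J=\la g,v\otimes\omega\ra=\ell\la\gamma,v\ra\le\ell\|\gamma\|\|v\|$. So $\|\gamma\|\le\|v\|/c$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
We must show that $\sum w_{\tau'}(f)/(\theta+c)\le r\|f\|^2/c$. Let $x_{ja}=\la ke_a,e_j\ra$ be the complex entries of $x$. For each of the three fields,
$$w_{\tau'}(f)=\frac1{2e}\sum_{j,a}\bigl(\|P_{\tau'}x_{ja}f\|^2+\|P_{\tau'}\bar x_{ja}f\|^2\bigr).$$
Complex conjugation permutes the spaces $\cH_\tau$ and preserves $\theta$. It is therefore enough to prove
\begin{equation}\label{half}
\sum_{\tau'}\frac1{\theta+c}\sum_{j,a}\|P_{\tau'}x_{ja}f\|^2\le\frac\ell c\|f\|^2 .
\end{equation}

Write $f(k)=\sum_i\la kv_i,v_i'\ra$, where $v_i\in V_\tau^{K'}$ and $\{v_i'\}$ is an orthonormal basis of $V_\tau$. Let $\Pi$ be the projection of $V_\tau\otimes E$ onto $V_{\tau'}$. Then
$$P_{\tau'}x_{ja}f=\sum_i\la k\,\Pi(v_i\otimes e_a),v_i'\otimes e_j\ra .$$
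The partial trace of $\Pi$ over $E$ is the scalar $\dim V_{\tau'}/\dim V_\tau$. So Schur orthogonality gives
$$\sum_j\|P_{\tau'}x_{ja}f\|^2=\frac{\sum_i\|\Pi(v_i\otimes e_a)\|^2}{\dim V_\tau},\qquad
\|f\|^2=\frac{\sum_i\|v_i\|^2}{\dim V_\tau}.$$
Thus \eqref{half} is Lemma \ref{res} summed over the vectors $v_i$.
\end{proof}

We can now prove the inequality that the second variation requires. We write $f^\perp=f-\int_Sf$.

\begin{prop}\label{lin}
Let $\alpha\in\cW$ and $\alpha<m/2$. There is $\epsilon>0$ such that for all $f\in L^{m/\beta}(S)$,
$$\sum_\chi\la A_\alpha\chi f,\chi f\ra\ \ge\ r\,\frac\alpha\beta\,\la A_\alpha f,f\ra+\epsilon\,\la A_\alpha f^\perp,f^\perp\ra .$$
\end{prop}

\begin{proof}
The three Hermitian forms are $K$-invariant, and they are continuous by Lemma \ref{bdd}. So we may assume $f\in\cH_\tau$. The left side is then $\sum a_{\tau'}w_{\tau'}(f)\ge0$. There is nothing to prove if $a_\tau=0$, and equality holds if $\tau=\emptyset$.

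In the remaining cases $\alpha+\ct(s)>0$ for all $s\in\tau$. By \eqref{Adef} and \eqref{theta}, $a_{\tau'}/a_\tau=(\theta+\alpha)/(\theta+\beta)$. Put $c=m/2$. By \eqref{H} we have $\Lambda\le c\le m-\ell$, and $c<\beta$. We use the identity
$$\frac{\theta+\alpha}{\theta+\beta}-\frac\alpha\beta
=\frac{\beta-\alpha}{\beta^2}\left(\frac{c\,\theta}{\theta+c}+\frac{(\beta-c)\,\theta^2}{(\theta+\beta)(\theta+c)}\right).$$
If a box is added, both $\theta+c$ and $\theta+\beta$ are positive. If a box $s$ is removed, then $\theta+c<\theta+\beta=-\alpha-\ct(s)<0$. In either case
$$0<(\theta+\beta)(\theta+c)\le(|\tau|+2m)^2 .$$
Theorem \ref{key} now gives
$$\sum_{\tau'}a_{\tau'}w_{\tau'}(f)-r\frac\alpha\beta a_\tau\|f\|^2\ \ge\
a_\tau\frac{(\beta-\alpha)(\beta-c)}{\beta^2(|\tau|+2m)^2}\sum_{\tau'}\theta^2w_{\tau'}(f).$$

By \eqref{Xb}, the last sum is $\kappa^{-2}\sum_b\|X_bf\|^2$, where $b$ runs over the standard real basis of $\F^{N\times r}$. The fields $X_b$ span every tangent space of $S$. So this sum is at least a fixed positive multiple of $\sum_i\|Y_if\|^2=\cC(\tau)\|f\|^2$. By (c), $\cC(\tau)$ is at least the sum of the squares of the row lengths, hence at least $|\tau|^2/(2\ell)$. Since $|\tau|\ge1$, the constant $\epsilon$ can be chosen independently of $\tau$.
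\end{proof}

\section{The sharp Hardy--Littlewood--Sobolev inequality}

From now on all functions are real-valued.

\begin{theo}\label{main}
Assume \eqref{H}. Let $\alpha\in\cW$, $\alpha<m/2$, and $p_*=m/(m-\alpha)$. Then
\begin{equation}\label{HLS}
\la A_\alpha f,f\ra\le\|f\|_{p_*}^2,\qquad f\in L^{p_*}(S).
\end{equation}
Equality holds if and only if $f(x)=c\,\Delta(1-w^*x)^{\alpha-m}$ with $c\in\R$ and $w\in\cD$. In particular, if $\alpha<(m-\ell+e)/2$, then
$$\left|\int_S\int_S\frac{f_1(x)f_2(y)}{\Delta(1-x^*y)^\alpha}\,dx\,dy\right|\le Z(\alpha)\,\|f_1\|_{p_*}\|f_2\|_{p_*},$$
and the constant \eqref{Z} is the best possible.
\end{theo}

Write $A=A_\alpha$. For $p_*\le p<2$ let $\Theta_p$ be the supremum of $\la Af,f\ra$ over $\|f\|_p=1$. It is finite by Lemma \ref{bdd}, and it is at least $1$. We call $h$ \emph{$p$-centered} if $\int_S|h|^p\chi=0$ for every $\chi$.

\begin{lemm}\label{second}
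If $h$ is a $p$-centered maximizer for $\Theta_p$, then
$$\epsilon\la Ah^\perp,h^\perp\ra\le r(p-p_*)\Theta_p .$$
\end{lemm}

\begin{proof}
Since $h$ is centered,
$$\|h(1+t\chi)\|_p^2=1+(p-1)t^2\int_S|h|^p\chi^2+o(t^2).$$
Maximality therefore gives $\la A\chi h,\chi h\ra\le(p-1)\Theta_p\int_S|h|^p\chi^2$. Sum over $\chi$ and apply Proposition \ref{lin}, noting that $\alpha/\beta=p_*-1$.
\end{proof}

\begin{lemm}\label{center}
For $0\ne h\in L^{p_*}(S)$ there is $g\in G$ such that $\pi_\beta(g)h$ is $p_*$-centered.
\end{lemm}

\begin{proof}
Normalize $\|h\|_{p_*}=1$. By \eqref{jw}, the integral $\int_S|h|^{p_*}\log j(g,x)\,dx$ depends only on $w=g^{-1}0$. It equals
$$\Psi(w)=-\tfrac12\log\Delta(1-w^*w)+\int_S|h|^{p_*}\log\Delta(1-w^*x)\,dx .$$
Let $w_n\to w_\infty\in\partial\cD$ and put $T_n=-\log(1-\|w_n\|)$. The first term of $\Psi(w_n)$ is at least $\kappa T_n/2-O(1)$.

The functions $T_n^{-1}\log\Delta(1-w_n^*x)$ are uniformly bounded. They tend to zero wherever $\Delta(1-w_\infty^*x)\ne0$. This holds almost everywhere, because $\Delta^2$ is a polynomial, $S$ is connected, and we can choose $x\in S$ with $w_\infty^*x\le0$. So the second term is $o(T_n)$.

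Thus $\Psi$ attains its minimum, say at $g$. Replace $g$ by $g_tg$ and differentiate. This gives $\int_S|h(x)|^{p_*}\chi_b(gx)\,dx=0$ for all $b$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $p_*<p<2$. By the compactness in Lemma \ref{bdd} there is a maximizer $h$ for $\Theta_p$. By Lemma \ref{inter} the form $\la Ah,h\ra$ is invariant under $\pi_\beta$. Hence
$$\|\pi_\beta(g)h\|_p^p=\int_S|h(x)|^p\,j(g,x)^{p\beta-m}\,dx$$
is smallest at $g=1$. Since $p\beta\ne m$, differentiation along $g_t$ shows that $h$ is $p$-centered. Lemma \ref{second} now gives
$$\Theta_p=\Bigl(\int_Sh\Bigr)^2+\la Ah^\perp,h^\perp\ra\le1+\frac r\epsilon(p-p_*)\Theta_p .$$
Thus $\Theta_p\to1$ as $p\downarrow p_*$. This proves \eqref{HLS} for bounded $f$, and by density for all $f$.

The constant function gives equality. By invariance and \eqref{jw}, so does every function listed in the theorem.

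Conversely, suppose that $\|h\|_{p_*}=1=\la Ah,h\ra$. By Lemma \ref{center}, some $h_1=\pi_\beta(g)h$ is a centered maximizer. Lemma \ref{second} with $p=p_*$ gives $\la Ah_1^\perp,h_1^\perp\ra=0$. Hence $|\int_Sh_1|=1=\|h_1\|_{p_*}$, and $h_1=\pm1$ because $p_*>1$. So $h=\pm j(g,\cdot)^{-\beta}$.

The bilinear inequality follows from Lemma \ref{inter} and the Cauchy--Schwarz inequality for the semidefinite form $\la A\cdot,\cdot\ra$.
\end{proof}

\begin{coro}\label{cor}
Let $f$ be a polynomial on $S$. For $\ell-1<\alpha<m/2$,
$$\|f\|_{m/\alpha}^2\le\sum_\tau\ \prod_{s\in\tau}\frac{m-\alpha+\ct(s)}{\alpha+\ct(s)}\ \|P_\tau f\|^2 .$$
If $\|f\|_2=1$, then
$$\int_Sf^2\log f^2\le\sum_\tau\ \sum_{s\in\tau}\frac{2m}{m+2\ct(s)}\ \|P_\tau f\|^2 .$$
\end{coro}

\begin{proof}
For the first inequality use $\la f,\phi\ra^2\le\la A^{-1}f,f\ra\la A\phi,\phi\ra$ and \eqref{HLS}. For the second, note that \eqref{HLS} becomes an equality at $\alpha=m/2$, and differentiate in $\alpha$ there.
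\end{proof}

Both inequalities are sharp, since they are equalities up to second order at $f=1+t\chi$. For $\F=\R$ and $r=1$ they are Beckner's inequalities \cite{Be}. For $\F=\C$ and $\alpha=(N-1)/2$, the eigenvalues in the first one are
$$\prod_{j=1}^r\frac{(\alpha+1-j+\tau_j^+)(\alpha+1-j+\tau_j^-)}{(\alpha+1-j)^2},$$
and $r=1$ gives the inequality of Jerison and Lee.

\section{The canonical function as a Sobolev extremal}

Let $q\ge r$, and let $\cD_q$ be the open unit ball of $\F^{q\times r}$. It is the Riemannian symmetric space of $G_q=U(q,r;\F)$. In the notation of \cite{Z2} the multiplicities are $a=d$, $\iota=d-1$, $2b=d(q-r)$, and
$$\rho_1=\tfrac d2(q+r)-1 .$$
If $z\in\cD_q$ has singular values $\tanh t_j$, the canonical function is
$$f_{-\sigma}(z)=\prod_{j=1}^r\cosh^{-\sigma}t_j=\Delta(1-z^*z)^{\sigma/(2\kappa)} .$$
Norms and inner products on $\cD_q$ refer to a fixed invariant measure $dV$.

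We recall that $f_{-\sigma}\in L^2$ for $\sigma>\rho_1$, and that its spherical transform is
\begin{equation}\label{sph}
\widetilde{f_{-\sigma}}(i\lambda)=\frac{c_0}{\gamma(\sigma)}\prod_{j=1}^r\Bigl|\Gamma\Bigl(\frac{\sigma-\rho_1+i\lambda_j}2\Bigr)\Bigr|^2,\qquad\lambda\in\R^r .
\end{equation}
Here $c_0$ does not depend on $\sigma$, and
$$\gamma(\sigma)=\prod_{j=0}^{r-1}\Gamma\Bigl(\frac{\sigma-dj}2\Bigr)\Gamma\Bigl(\frac{\sigma+2-d-dj}2\Bigr).$$
For $\sigma>2\rho_1$ this is \cite[Lemma 3.1 and Theorem 3.2]{Z2}; see \cite{Ne1,Z1} for the cases with $\iota=0$ or $b=0$. It extends to $\sigma>\rho_1$ by analytic continuation in $L^2$.

For $\sigma'>\sigma>\rho_1$, let $\cP=\cP_{\sigma,\sigma'}$ be the invariant self-adjoint operator on $L^2(\cD_q)$ with spherical multiplier
$$\prod_{j=1}^r\left|\frac{\Gamma(\frac12(\sigma'-\rho_1+i\lambda_j))}{\Gamma(\frac12(\sigma-\rho_1+i\lambda_j))}\right|^2 .$$
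It is positive and has a bounded inverse. By \eqref{sph},
\begin{equation}\label{PB}
\cP f_{-\sigma}=Cf_{-\sigma'},\qquad C=\gamma(\sigma')/\gamma(\sigma).
\end{equation}
If $\sigma'-\sigma$ is an even integer, $\cP$ is a differential operator. For $\sigma'=\sigma+2$ it is $4^{-r}$ times the operator in \eqref{BS}, and \eqref{PB} is the Bernstein--Sato formula.

\begin{theo}\label{sob}
Let $\sigma'>\sigma>\rho_1$. Suppose that $\sigma+\sigma'=d(N+1)-2$ for an integer $N$ satisfying \eqref{H}. Put $M=\int f_{-\sigma-\sigma'}\,dV$. Then for all $v$ in the domain of $\cP^{1/2}$,
$$\|\cP^{1/2}v\|_2^2\ \ge\ \frac{\gamma(\sigma')}{\gamma(\sigma)}\,M^{\frac{\sigma'-\sigma}{\sigma'+\sigma}}\ \|v\|_{1+\sigma'/\sigma}^2 .$$
Equality holds if and only if $v$ is a multiple of a $G_q$-translate of $f_{-\sigma}$.
\end{theo}

The number $M$ is a Selberg integral, evaluated in \cite[Lemma 3.1]{Z2}.

\begin{proof}
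Put $\alpha=\sigma/\kappa$. Then $\beta=\sigma'/\kappa$ and $\ell-1<\alpha<m/2$. Put $p=m/\beta$, so that $p'=1+\sigma'/\sigma$. The condition $\sigma+\sigma'>2\rho_1$ gives $N\ge q+r$.

\emph{Transfer to $\cD_q$.} Let $z$ be the top $q\times r$ block of $x\in S$. It lies in $\cD_q$ for almost every $x$. The functions of $z$ are exactly the $U(N-q,\F)$-invariant functions on $S$, and $A_\alpha$ preserves them. The map $x\mapsto z$ commutes with $G_q\subset G$, and $j(g,x)$ depends only on $z$ for $g\in G_q$. By \eqref{cov} and \eqref{Xb}, the image of $dx$ is therefore $M^{-1}f_{-\sigma-\sigma'}\,dV$.

Define $\cB:L^p(\cD_q)\to L^{p'}(\cD_q)$ by
$$\cB(f_{-\sigma'}h)=f_{-\sigma}\,A_\alpha h .$$
This operator is symmetric, and $\cB f_{-\sigma'}=f_{-\sigma}$. It commutes with $G_q$ by Lemma \ref{inter}. Theorem \ref{main} becomes
\begin{equation}\label{Bineq}
\la\cB\phi,\phi\ra\le M^{1-2/p}\|\phi\|_p^2 .
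\end{equation}

We determine the cases of equality. Suppose $\Delta(1-w^*x)$ is constant on $S$. Choosing $x$ with $w^*x=\pm(w^*w)^{1/2}$ shows that $w=0$. By the cocycle property, a nonzero extremal in Theorem \ref{main} therefore determines its point $w$. If the extremal is $U(N-q,\F)$-invariant, then $w\in\cD_q$. So the extremals of \eqref{Bineq} are the multiples of the translates of $f_{-\sigma'}$.

\emph{Identification of $\cB$.} We claim that $\cB\phi=C\cP^{-1}\phi$ for $\phi\in L^p\cap L^2$. Let $\psi\in L^{p'}+L^2$ be the difference of the two sides. Both operators are symmetric, commute with $G_q$, and map $f_{-\sigma'}$ to $f_{-\sigma}$. Hence $\psi$ is orthogonal to all translates of $f_{-\sigma'}$. By \eqref{jw} this means that
$$\int\psi(z)f_{-\sigma'}(z)\,\Delta(1-w^*z)^{-\beta}\,dV(z)=0,\qquad w\in\cD_q .$$
Since $\beta>\ell-1$, all coefficients in the Faraut--Kor\'anyi expansion \cite{FK} of $\det(1-w^*z)^{-\beta}$ are positive. Thus
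$$\Delta(1-w^*z)^{-\beta}=\sum_iQ_i(z)\overline{Q_i(w)},$$
where $\{Q_i\}$ is a homogeneous basis of the polynomials on the real vector space $\F^{q\times r}$. So all moments of the finite measure $\psi f_{-\sigma'}\,dV$ on the bounded set $\cD_q$ vanish, and $\psi=0$.

\emph{Duality.} For $\phi\in L^p\cap L^2$ we obtain
\begin{equation}\label{dual}
\la v,\phi\ra^2\le\|\cP^{1/2}v\|_2^2\ C^{-1}\la\cB\phi,\phi\ra .
\end{equation}
Together with \eqref{Bineq} this shows that $v\in L^{p'}$ and proves the inequality. Then \eqref{dual} extends to all $\phi\in L^p$.

For $v=f_{-\sigma}$ both sides of the inequality equal $CM$, by \eqref{PB}. Conversely, suppose that $v\ne0$ gives equality. By \eqref{dual}, $\phi=|v|^{p'-2}v$ is an extremal of \eqref{Bineq}. Hence $v$ is a multiple of a translate of $f_{-\sigma'}^{\,p-1}=f_{-\sigma}$.
\end{proof}

\begin{rema}
For the operator in \eqref{BS}, Theorem \ref{sob} applies when $-\delta=\frac d2(N+1)-2>\rho_1$ and $N$ satisfies \eqref{H}. It thus covers all sufficiently large $-\delta\in\frac d2\mathbb Z$.

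Three questions remain open. First, we do not know whether the arithmetic condition on $\sigma+\sigma'$ can be dropped, or whether Theorem \ref{sob} has a version for the arbitrary multiplicities of \cite{Z2}. Our proof needs the manifold $S$. Second, the condition $\Lambda\le m/2$ for $\F=\R,\HH$ comes from Lemma \ref{fund} and may be unnecessary. Third, for $\alpha\notin\cW$ the form $\la A_\alpha f,f\ra$ is indefinite, and we do not determine the best constant.
\end{rema}

\end{document}
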